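# The one-sided $A_2$ theorem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Calderón–Zygmund operators on $\mathbb R^d$ with kernels supported in a half-space or an orthant are bounded on $L^p(w)$ for all one-sided Muckenhoupt weights. The norm is at most $C[w]^{\max(1,1/(p-1))}$, and this exponent is sharp. Parabolic dilations and operator-valued kernels are allowed. For $d\ge2$ even the qualitative statement was open. If the kernel may jump at the boundary of its support, the statement is false, but it holds with $w^\theta$ in place of $w$ for every $0<\theta<1$. We also show that the one-sided $A_p$ condition does not imply the strong type of the one-sided maximal operator when $d\ge 2$.

## 1. Introduction

### 1.1. The problem and previous results

An operator is *causal* if its value at a point depends only on the past of that point. Such operators should admit more weights than the Muckenhoupt class.

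On the line this is well understood. Sawyer [S] introduced the one-sided $A_p$ classes. Aimar, Forzani and Martín-Reyes [AFM] proved that one-sided singular integrals are bounded for these weights, and Chill and Król [CK] treated operator-valued kernels. Chen, Han and Lacey [CHL] conjectured a one-sided version of Hytönen's $A_2$ theorem [H1] and proved it for martingale transforms. Green, Petrov and Wick [GPW] proved it up to a logarithm, and Lerner [L2] has now proved it on the line. Sharp $A_p$ bounds are the subject of the later preprint [X]. I have seen only parts of [L2] and [X], and I claim nothing new for $d=1$.

For $d\ge2$, Green, Petrov and Wick write that "it is not even known whether $w\in A_2^\uparrow$ qualitatively characterizes boundedness on $L^2(\mathbb R^d,w)$ for upward-mapping CZOs". The closest results I know are the following.

* Hytönen and Rosén [HR] obtained a partly causal sparse bound. They note that it cannot give one-sided weighted estimates.
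* Forzani, Martín-Reyes and Ombrosi [FMO] characterized the weak type of the one-sided maximal operator in the plane. To my knowledge the strong type has remained open.
* Kinnunen and Saari [KS] proved strong type bounds for parabolic maximal operators with a positive time lag.

This paper answers the question of [GPW] and proves the sharp quantitative theorem in every dimension.

### 1.2. Setting

Fix integers $1\le m\le d$ and $a_1,\dots,a_d\ge1$. Put
$$\bar a=\max_i a_i,\qquad \nu=\sum_i a_i,\qquad \rho(x)=\max_i|x_i|^{1/a_i}.$$
Then $\rho(x-y)$ is a metric, and its balls $B(z,r)$ have measure $2^dr^\nu$. A *cube of side $\ell$* is a set $\prod_i[c_i,c_i+\ell^{a_i})$. We write
$$y\prec x\quad\text{if}\quad y_i<x_i\ \text{ for all } i\le m.$$
The main cases are the half-space ($m=1$, $a_i=1$), the orthant ($m=d$, $a_i=1$), and parabolic space-time ($m=1$, exponents $2,1,\dots,1$).

Throughout, $1<p<\infty$ and $\beta=\max\{1,1/(p-1)\}$. A *weight* is a function $w>0$ such that $w$ and $\sigma=w^{1-p'}$ are locally integrable. For $0\le\gamma<1$ let
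$$B_\gamma^\pm(z,r)=\{x\in B(z,r):\ \pm(x_i-z_i)>\gamma r^{a_i}\text{ for all }i\le m\},$$
$$[w]_{p,\gamma}=\sup_{z,r}\ r^{-\nu p}\,w(B_\gamma^+(z,r))\,\sigma(B^-_\gamma(z,r))^{p-1},\qquad M_\gamma^\pm f(x)=\sup_r\ r^{-\nu}\int_{B^\pm_\gamma(x,r)}|f|.$$
The class $A_p^\uparrow$ is defined by $[w]_{A_p^\uparrow}:=[w]_{p,0}<\infty$. Up to normalization and orientation, this is the class of [GPW] for the half-space and that of [FMO] for the orthant. The one-sided Fujii–Wilson constants are
$$[v]_\infty^\pm=\sup_{Q\text{ cube}}\frac1{v(Q)}\int_QM^\pm_{1/2}(v1_Q),\qquad \mathcal I(w)=([w]_\infty^+)^{1/p'}+([\sigma]_\infty^-)^{1/p}.$$

Let $X,Y$ be Banach spaces. Let $T:L^{p_0}(\mathbb R^d;X)\to L^{p_0}(\mathbb R^d;Y)$ be linear and bounded for some $1<p_0<\infty$. Suppose that $Tf(x)=\int K(x,y)f(y)\,dy$ for bounded compactly supported $f$ and a.e. $x\notin\operatorname{supp}f$. We call $T$ a **causal CZO** if
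$$K(x,y)=0\ \text{ unless }y\prec x,\qquad \|K(x,y)\|\le C\rho(x-y)^{-\nu},$$
and
$$\|K(x,y)-K(x',y')\|\le\omega(t)\,\rho(x-y)^{-\nu}\tag{1}$$
whenever $x=x'$ or $y=y'$, and $\rho(x-x')+\rho(y-y')\le t\rho(x-y)$ with $t\le\frac12$. The modulus $\omega$ is nondecreasing and $\int_0^1\omega(t)\,dt/t<\infty$. Thus a causal CZO is an ordinary Calderón–Zygmund operator with a support condition.

If (1) is required only when $y\prec x$ and $y'\prec x'$, we call $T$ a **causal CZO with jumps**. This larger class is the one considered in [HR, GPW]. The two classes coincide when $d=1$.

### 1.3. Results

**Theorem A.** *Let $T$ be a causal CZO with $\int_0^1\omega(t)\log^{m+2}(e/t)\,\frac{dt}t<\infty$; for example, let $T$ have a Hölder kernel. Then for every $w\in A_p^\uparrow$,*
$$\|T\|_{L^p(w;X)\to L^p(w;Y)}\le C\,[w]_{A_p^\uparrow}^{1/p}\,\mathcal I(w)\le C'\,[w]_{A_p^\uparrow}^{\beta}.$$
*The constants do not depend on $w$, and the exponent $\beta$ cannot be lowered.*

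**Theorem B.**

1. *Every causal CZO with jumps is bounded on $L^p(w^\theta)$ for all $w\in A_p^\uparrow$ and $0<\theta<1$.*
2. *If $d\ge2$, there is $w\in A_p^\uparrow$ such that the maximal operator $M_0^-$, and some scalar causal CZO with jumps and $\omega(t)=Ct$, are unbounded on $L^p(w)$. For the half-plane one can take the causal Beurling transform of [HR].*

To measure how far a direction is from the boundary of the causal cone, put
$$\tau(x)=\min_{i\le m}\frac{(x_i)_+}{\rho(x)^{a_i}}\in[0,1].$$

**Theorem C.**

1. *All scalar causal CZOs with Hölder kernels, of any exponent, are bounded on $L^p(w)$ if and only if $\sup_{0<\gamma<1}\gamma^\varepsilon[w]_{p,\gamma}<\infty$ for every $\varepsilon>0$.*
2. *If the kernel of a causal CZO vanishes for $\tau(x-y)<\delta$, where $0<\delta\le1$, then $\|T\|_{L^p(w)}\le C_\delta[w]_{p,c\delta}^\beta$ with $c=c(\bar a)>0$.*

In the parabolic case, part 2 applies to every Kinnunen–Saari weight, since their class does not depend on the positive lag [KS].

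The last theorem concerns $(t,x)\in\mathbb R^{1+n}$ with the parabolic geometry. Let $(A^{ij}(t))$ be measurable, symmetric, bounded and uniformly elliptic. Let $u$ be the solution of
$$\partial_tu-A^{ij}(t)\partial_{ij}u+u=f$$
given by the fundamental solution.

**Theorem D.** *There is $\varepsilon_0>0$, depending only on $n$ and the ellipticity constants, with the following property. If $[w]_{p,\gamma}\le We^{\varepsilon_0/\gamma}$ for all $0<\gamma<1$, then*
$$\|u\|_{L^p(w)}+\|D_x^2u\|_{L^p(w)}+\|\partial_tu\|_{L^p(w)}\le CW^\beta\|f\|_{L^p(w)}.$$
*In particular this holds for every $w\in A_p^\uparrow$, with $W=[w]_{A_p^\uparrow}$.*

Stinga and Torrea [ST] proved such an estimate for two-sided parabolic $A_p$ weights.

### 1.4. Method

One step of our argument has a parallel in [ST]. There the solution operator of a parabolic equation is treated as a vector-valued Calderón–Zygmund operator on the parabolic metric space. In [ST, §7], truncations by balls are exchanged for truncations in time. This works because the kernel is small on thin time slabs away from the diagonal, so those slabs can be estimated without cancellation.

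Every causal kernel satisfying (1) is small on thin slabs. We show that a one-sided weight costs only a power of $k$ on slabs of relative thickness $2^{-k}$.

We sort cubes by the size of the *two-sided* $A_p$ product. Where it is small, we use Lerner's stopping argument. Where it is large, we discard cancellation. The main new step, Lemma 5, is a Carleson packing estimate for the terms of the second kind.

**Notation.** We write $\langle f\rangle_E$ for an average and $\langle f\rangle_E^\sigma$ for a $\sigma$-average. $M$ is the uncentered maximal operator over $\rho$-balls. $3Q$ is the box concentric with $Q$ with all edges tripled. We put $e_r=(r^{a_1},\dots,r^{a_m},0,\dots,0)$. Implicit constants depend only on the geometry, on $p$, and on the constants of $T$.

## 2. The main estimate

A *type* is a vector $\mathbf k=(k_1,\dots,k_m)$ of nonnegative integers. We write $k=\max_ik_i$ and put $k_i=0$ for $i>m$. A *$\mathbf k$-box of scale $L$* is a half-open box $R$ with edge lengths
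$$H_i=2^{-k_i}L^{a_i}.$$
We write $L_R=L$. Put $c_0=64^{-\bar a}$. A pair $(U,V)$ of subsets of $R$ is *separated in $R$* if
$$x_i-y_i\ge c_0H_i\qquad\text{for all }y\in U,\ x\in V,\ i\le m.$$
A *majorant* for $w$ is a sequence $W_k\in(0,\infty]$, $k\geq 0$, with $W_0<\infty$ and
$$w(V)\,\sigma(U)^{p-1}\le W_k\,L^{\nu p}\tag{2}$$
for every measurable pair $(U,V)$ separated in a $\mathbf k$-box of scale $L$. Finally, let
$$\eta_k=\sup\{\rho(x-y)^\nu\|K(x,y)\|:\ \tau(x-y)\le2^{4\bar a-k}\}.$$

**Theorem E.** *Let $T$ be a causal CZO with jumps, and let $(W_k)$ be a majorant for $w$. Then*
$$\|T\|_{L^p(w)}\lesssim\mathcal I(w)\Big[W_0^{1/p}+\sum_{k:\,\eta_k>0}\eta_k\,(1+k)^m\Big(1+k+\log^+\frac{W_k}{W_0}\Big)^2W_k^{1/p}\Big].$$

The proof occupies Sections 3–5. We first record some facts about majorants.

**Lemma 1.**

* (a) *Inequality (2) holds with $W_k=[w]_{p,\,c_02^{-k-2}}$, and hence with $W_k=[w]_{A_p^\uparrow}$.*
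* (b) *If $(W_k)$ is a majorant for $w$ and $0<\theta<1$, then $(2^{-kp(1-\theta)}W_k^\theta)$ is a majorant for $w^\theta$.*
* (c) *For every majorant, $1\lesssim[w]_\infty^+\lesssim W_0$ and $1\lesssim[\sigma]_\infty^-\lesssim W_0^{1/(p-1)}$. Hence $W_0^{1/p}\mathcal I(w)\lesssim W_0^\beta$.*

*Proof.* (a) Choose $z\in R$ so that, for $i\le m$, $z_i$ is the midpoint of $\sup_{y\in U}y_i$ and $\inf_{x\in V}x_i$. Then $U\subset B_\gamma^-(z,L)$ and $V\subset B_\gamma^+(z,L)$ with $\gamma=c_02^{-k-2}$.

(b) Apply Hölder's inequality to $w^\theta(V)$ and $\sigma^\theta(U)$, and use $|R|\le2^{-k}L^\nu$.

(c) The lower bounds follow from Lebesgue's differentiation theorem. For the upper bound, let $Q$ have side $\ell$, let $x\in Q$, and suppose that $V=B^+_{1/2}(x,r)$ meets $Q$. Then $r\le2\ell$, and
$$U=\{y\in Q\cap B(x,r):\ 0<y_i-x_i<r^{a_i}/4\text{ for }i\le m\}$$
has measure comparable to $r^\nu$. The pair $(U,V)$ is separated in a cube of side $2r$. By (2) and Jensen's inequality,
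$$r^{-\nu}w(V)\lesssim W_0\langle\sigma\rangle_U^{1-p}\le W_0\langle w^{1/2}\rangle_U^2\lesssim W_0\,M(w^{1/2}1_Q)(x)^2.$$
Take the supremum over such $r$, integrate over $Q$, and use the $L^2$ bound for $M$. This gives $[w]^+_\infty\lesssim W_0$. For $\sigma$, reverse the order and exchange $(w,p)$ with $(\sigma,p')$. ∎

## 3. Positive shifts

We use the three shifted dyadic systems on the line,
$$\mathcal D^u=\{2^j([0,1)+n+(-1)^ju/3):\ j,n\in\mathbb Z\},\qquad u=0,1,2.$$
Fix a type $\mathbf k$, indices $u_1,\dots,u_d\in\{0,1,2\}$, and a residue class modulo 6. Let $\mathcal R$ consist of the $\mathbf k$-boxes of scale $2^j$, with $j$ in that class, whose $i$-th side lies in $\mathcal D^{u_i}$. Any two members of $\mathcal R$ are nested or disjoint. Each $R\in\mathcal R$ is partitioned by its *children*, the members of scale $L_R/64$ contained in it.

A **shift of type $\mathbf k$** is such a family $\mathcal R$ together with two children $R^-,R^+$ of each $R$, possibly equal. We require that they occupy the same relative positions in every $R$. We also require that, for all $i$, their $i$-th sides have distance at least $H_i/8$ from the endpoints of the $i$-th side of $R$. The number of shifts of a given type is bounded independently of the type.

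The shift is **separated** if $x_i-y_i\ge H_i/16$ for all $x\in R^+$, $y\in R^-$ and $i\le m$.

**Lemma 2.** *Let $L\in2^{\mathbb Z}$ and $|x_i-y_i|<L^{a_i}/4$ for all $i$.*

* (a) *Some shift of type $\mathbf 0$ has a box $R$ of scale $L$ with $x\in R^+$ and $y\in R^-$.*
* (b) *If $y\prec x$, the same holds for a separated shift of the type $\mathbf k$ determined by $H_i/8\le x_i-y_i<H_i/4$, $i\le m$.*

*Proof.* In both cases $|x_i-y_i|<H_i/4$ for all $i$. Choose $c_i\in(H_i/3)\mathbb Z$ with
$$H_i/6\le\min(x_i,y_i)-c_i<H_i/2.$$
The interval $[c_i,c_i+H_i)$ lies in one of the three systems, and $x_i,y_i\in[c_i+H_i/6,\,c_i+3H_i/4]$. Let $R$ be the product of these intervals, and let $R^+\ni x$ and $R^-\ni y$ be children. Their edges are at most $H_i/64$, which gives the required distances. ∎

**Lemma 3.** *Fix a shift and a finite family $\mathcal S\subset\mathcal R$. Suppose that for each $R\in\mathcal S$ the members of $\mathcal S$ strictly inside $R$ cover at most half of $R$, and that*
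$$w(R^+)\sigma(R^-)^{p-1}\le A|R|^p.$$
*Suppose also that for all $R_0\in\mathcal R$,*
$$\sum_{R\in\mathcal S,\,R\subset R_0}\sigma(R^-)\le C_\sigma\,\sigma(R_0),\qquad\sum_{R\in\mathcal S,\,R\subset R_0}w(R^+)\le C_w\,w(R_0).\tag{3}$$
*Then for $f,g\ge0$,*
$$\sum_{R\in\mathcal S}\frac1{|R|}\int_{R^-}f\sigma\int_{R^+}gw\le C_pA^{1/p}\big(1+C_\sigma^{1/p}+C_w^{1/p'}\big)\|f\|_{L^p(\sigma)}\|g\|_{L^{p'}(w)}.$$

The proof combines testing estimates in the style of [HL, CHL] with the parallel stopping argument presented in [H2].

*Proof. Step 1: testing.* Put $s_R=\sigma(R^-)/|R|$ and fix $R_0\in\mathcal R$. For $b\in\mathbb Z$ let
$$\mathcal S_b=\{R\in\mathcal S:\ R\subset R_0,\ 2^b\le s_R<2^{b+1}\}.$$
Let $\mathcal S_{b,j}$ consist of those members with exactly $j$ strict ancestors in $\mathcal S_b$. They are disjoint, and their total measure is at most $2^{-j}\sum_{\mathcal S_b}|R|$. Put $\Omega_{b,j}=\bigcup_{R\in\mathcal S_{b,j}}R^+$.

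For $R\in\mathcal S_b$ we have $w(R^+)\le A2^{-b(p-1)}|R|$ and $|R|\le2^{-b}\sigma(R^-)$. Hence
$$2^{bp}w(\Omega_{b,j})\le2^{-j}A\sum_{R\in\mathcal S_b}\sigma(R^-).$$
A finite sum of distinct powers of 2 is at most twice its largest term. Therefore
$$\Big\|\sum_{R\in\mathcal S,\,R\subset R_0}s_R1_{R^+}\Big\|_{L^p(w)}\le4\sum_{j\ge0}\Big(\sum_b2^{bp}w(\Omega_{b,j})\Big)^{1/p}\le C_p\big(AC_\sigma\sigma(R_0)\big)^{1/p}.\tag{4}$$
Symmetrically,
$$\Big\|\sum_{R\in\mathcal S,\,R\subset R_0}\frac{w(R^+)}{|R|}1_{R^-}\Big\|_{L^{p'}(\sigma)}\le C_pA^{1/p}\big(C_ww(R_0)\big)^{1/p'}.\tag{5}$$

*Step 2: stopping.* By Hölder's inequality we may assume that $\mathcal S$ has a single maximal box. Start from this box and build $\mathcal F\subset\mathcal R$ as follows: given $F\in\mathcal F$, add the maximal $F'\subset F$ with $\langle f\rangle^\sigma_{F'}>2\langle f\rangle_F^\sigma$. Build $\mathcal G$ in the same way from $(g,w)$. Doob's inequality gives the standard bounds
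$$\sum_{F\in\mathcal F}(\langle f\rangle_F^\sigma)^p\sigma(F)\le C_p\|f\|^p_{L^p(\sigma)},\qquad\sum_{G\in\mathcal G}(\langle g\rangle_G^w)^{p'}w(G)\le C_p\|g\|^{p'}_{L^{p'}(w)}.\tag{6}$$
Let $F_R$ be the smallest member of $\mathcal F$ containing $R^-$, and $G_R$ the smallest member of $\mathcal G$ containing $R^+$.

If $F_R=R^-$ and $G_R=R^+$, the term of $R$ is at most
$$A^{1/p}\,\langle f\rangle_{R^-}^\sigma\sigma(R^-)^{1/p}\,\langle g\rangle^w_{R^+}w(R^+)^{1/p'}.$$
The maps $R\mapsto R^\pm$ are injective, so Hölder's inequality and (6) control these terms.

For every other $R$, one of $F_R,G_R$ contains $R$. The two are then nested, and the larger contains $R$. Consider those with $G_R\subset F_R$. Let $\mathcal S(F)$ be the set of such $R$ with $F_R=F$, and put
$$g_F=\sup_{R\in\mathcal S(F)}\langle g\rangle_{G_R}^w1_{G_R}.$$
A given $G$ occurs in at most two of the functions $g_F$. Indeed, if $G=G_R\supset R$, then $F$ is the smallest member of $\mathcal F$ containing $G$. If $G=R^+$, then $G$ determines $R$ and hence $F$. So (6) gives
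$$\sum_F\|g_F\|_{L^{p'}(w)}^{p'}\le C_p\|g\|_{L^{p'}(w)}^{p'}.$$
By (4), the terms in $\mathcal S(F)$ sum to at most
$$4\langle f\rangle_F^\sigma\int\Big(\sum_{R\in\mathcal S(F)}s_R1_{R^+}\Big)g_F\,w\le C_p(AC_\sigma)^{1/p}\langle f\rangle^\sigma_F\,\sigma(F)^{1/p}\|g_F\|_{L^{p'}(w)}.$$
Sum over $F$ using Hölder's inequality and (6). The case $F_R\subset G_R$ is symmetric and uses (5). ∎

For a shift and a family $\mathcal A\subset\mathcal R$, define
$$\Pi(R)=L_R^{-\nu p}\,w(R^+)\sigma(R^-)^{p-1},\qquad S_{\mathcal A}f=\sum_{R\in\mathcal A}L_R^{-\nu}\,1_{R^+}\int_{R^-}f.$$
For $\Lambda\ge1$, call $\mathcal A$ *$\Lambda$-Carleson* if $\sum_{R\in\mathcal A,\,R\subset R_0}|R|\le\Lambda|R_0|$ for all $R_0\in\mathcal R$.

**Lemma 4.** *Fix a shift of type $\mathbf k$. If $\mathcal A$ is $\Lambda$-Carleson and $\Pi\le A$ on $\mathcal A$, then*
$$\|S_{\mathcal A}\|_{L^p(w)}\lesssim\Lambda(1+k)A^{1/p}\,\mathcal I(w).$$

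*Proof.* By monotone convergence we may assume that $\mathcal A$ is finite. The *generation* of a member is its number of strict ancestors in $\mathcal A$. The total measure of the members $j$ generations below $R$ is nonincreasing in $j$, and its sum over $j$ is at most $\Lambda|R|$. So it is at most $|R|/2$ for $j=q:=\lceil2\Lambda\rceil$. By iteration it is at most $2^{-n}|R|$ for $j=nq$.

Take $n=\nu(k+7)+1$, and split $\mathcal A$ into $nq\lesssim\Lambda(1+k)$ families according to the generation modulo $nq$. Let $\mathcal S$ be one of them. For $R\in\mathcal S$, let $E_R$ be $R$ minus all members of $\mathcal S$ strictly inside $R$. The sets $E_R$ are disjoint, and
$$|R\setminus E_R|\le2^{-n}|R|\le s^\nu/2,\qquad\text{where } s=2^{-k-7}L_R.$$

We now verify (3). Put $r=8s$, so that $r^{a_i}\le H_i/16$. Tile $R^+$ by cubes $P$ of side $s$, and let $P'=P-\frac34e_r$. The cubes $P'$ are disjoint and lie in $R$, so $|P'\cap E_R|\ge s^\nu/2$. Moreover $P\subset B^+_{1/2}(x,r)$ for every $x\in P'$. Hence
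$$w(R^+)\lesssim\int_{E_R}r^{-\nu}w\big(B^+_{1/2}(x,r)\cap R\big)\,dx.$$
Given $R_0\in\mathcal R$, put $r_0=2^{-k-4}L_{R_0}$. Summing over $R$ gives
$$\sum_{R\in\mathcal S,\,R\subset R_0}w(R^+)\lesssim\int_{R_0}\sup_{r\le r_0}r^{-\nu}w\big(B_{1/2}^+(x,r)\cap R_0\big)\,dx.$$
Tile $R_0$ by cubes $J$ of side $r_0$. Each $3J\cap R_0$ lies in a cube $\hat J\subset R_0$ of side $4r_0$, and the cubes $\hat J$ have bounded overlap. The last integral is therefore at most
$$\sum_J\int_{\hat J}M^+_{1/2}(w1_{\hat J})\lesssim[w]^+_\infty\,w(R_0).$$
So (3) holds with $C_w\lesssim[w]_\infty^+$, and symmetrically with $C_\sigma\lesssim[\sigma]_\infty^-$.

Finally, $|R|=\vartheta L_R^\nu$ with $\vartheta=2^{-\sum_ik_i}$. Thus $S_{\mathcal S}$ is $\vartheta$ times the operator in Lemma 3, and that lemma applies with $\vartheta^{-p}A$ in place of $A$. The factors $\vartheta$ cancel, and $\|S_{\mathcal S}\|_{L^p(w)}\lesssim A^{1/p}\mathcal I(w)$. ∎

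## 4. The packing lemma

Fix a majorant $(W_k)$ for $w$. The two-sided product
$$D(x,r)=\langle w\rangle_{B(x,r)}\langle\sigma\rangle_{B(x,r)}^{p-1}$$
is in general unbounded. The next lemma says that there are few boxes on which $D$ is large while the one-sided product $\Pi$ is not small.

**Lemma 5.** *There is $C_1$, depending only on the geometry and $p$, with $C_1W_0\ge2$ and the following property. Fix a separated shift of type $\mathbf k$ with $W_k<\infty$, and an integer $b\ge1$. Let $\mathcal A$ be a family of boxes $R\in\mathcal R$ such that*
$$D(x,4L_R)>C_1W_0\quad\text{for all }x\in R\tag{7}$$
*and $\Pi(R)\ge2^{-b}W_k$. Then $\mathcal A$ is $CN^2$-Carleson, where*
$$N=b+k+\lceil\log_2^+(W_k/W_0)\rceil.$$

*Proof.* Fix $R\in\mathcal A$ and write $L=L_R$.

*Step 1: a two-sided bound in the gap.* Define a box $R^0\subset R$ as follows. For $i\le m$, its $i$-th side is the middle third of the gap between the $i$-th sides of $R^-$ and $R^+$. Its other sides are those of $R$. Its edges are at least $H_i/48$, and both $(R^-,R^0)$ and $(R^0,R^+)$ are separated in $R$. By (2),
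$$w(R^0)\sigma(R^0)^{p-1}\cdot w(R^+)\sigma(R^-)^{p-1}=w(R^+)\sigma(R^0)^{p-1}\cdot w(R^0)\sigma(R^-)^{p-1}\le W_k^2L^{2\nu p}.$$
The lower bound on $\Pi(R)$ now gives
$$w(R^0)\sigma(R^0)^{p-1}\le2^bW_kL^{\nu p}\le2^NW_0L^{\nu p}.\tag{8}$$

*Step 2: a chain removes the factor $2^N$.* Put $r=2^{-14N}L$. Since $k\le N$,
$$5Nr^{a_i}\le5N2^{-13N}H_i<H_i/192.$$
Let $Z$ be the box concentric with $R^0$ with edges half as long. Then $|Z|\gtrsim|R|$. For $z\in Z$, the balls
$$B_j=B(z+4je_r,\,r),\qquad 1\le j\le N,$$
lie in $R^0$. Each pair $(B_j,B_{j+1})$ is separated in a cube of side $6r$, so
$$\langle w\rangle_{B_{j+1}}\langle\sigma\rangle_{B_j}^{p-1}\le6^{\nu p}W_0.$$
By (8), $\langle w\rangle_{B_1}\langle\sigma\rangle_{B_N}^{p-1}\le2^{N(1+14\nu p)}W_0$. Regrouping the factors cyclically, we obtain
$$\prod_{j=1}^ND(z+4je_r,r)=\langle w\rangle_{B_1}\langle\sigma\rangle_{B_N}^{p-1}\prod_{j=1}^{N-1}\langle w\rangle_{B_{j+1}}\langle\sigma\rangle_{B_j}^{p-1}\le(C_0W_0)^N,$$
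where $C_0=6^{\nu p}2^{1+14\nu p}$. So at least one factor on the left is at most $C_0W_0$. It follows that $N$ translates of the set
$$G=\{z:\ B(z,r)\subset R,\ D(z,r)\le C_0W_0\}$$
cover $Z$. Hence $|G|\gtrsim|R|/N$.

*Step 3: passing to all smaller scales.* Choose a maximal disjoint family of balls $B=B(z,r)$ with $z\in G$. The balls $B(z,2r)$ cover $G$, so the chosen balls have total measure $\gtrsim|R|/N$. By the weak $(1,1)$ bound for $M$, there is a geometric constant $C_2$ such that
$$M(w1_B)\le C_2\langle w\rangle_B\quad\text{and}\quad M(\sigma1_B)\le C_2\langle\sigma\rangle_B$$
on at least half of $B(z,r/2)$. At such points $x$,
$$D(x,s)\le C_2^pC_0W_0\qquad\text{for all }s\le r/2.$$
Choose $C_1\ge C_2^pC_0$ so large that $C_1W_0\ge2$. This is possible because $W_0\gtrsim1$ by Lemma 1(c).

*Step 4: packing.* Define
$$r_*(x)=\inf\{s\in2^{\mathbb Z}:\ D(x,s)>C_1W_0\}.$$
This function does not depend on $R$. By (7), $r_*\le4L_R$ on $R$. By Step 3, the set
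$$E(R)=\{x\in R:\ 2^{-14N}L_R\le r_*(x)\le4L_R\}$$
has measure $\gtrsim|R|/N$. Boxes of the same scale are disjoint, so each point lies in at most $14N+3$ of the sets $E(R)$. Therefore
$$\sum_{R\in\mathcal A,\,R\subset R_0}|R|\lesssim N\sum_{R\in\mathcal A,\,R\subset R_0}|E(R)|\lesssim N^2|R_0|.\qquad∎$$

## 5. Proof of Theorem E

A *dyadic cube* is a cube of side $\ell\in2^{\mathbb Z}$ whose sides are standard dyadic intervals. It has $2^\nu$ dyadic children, of side $\ell/2$. We write $|f|$ for the pointwise norm of a vector-valued function.

The next lemma is the stopping step of Lerner [L1], in the form given by Lerner and Ombrosi [LO]. Jumps are handled as in [HR, §3].

**Lemma 6.** *Let $T$ be a causal CZO with jumps, let $f$ be bounded, and let $Q$ be a dyadic cube. There are disjoint dyadic cubes $P\subsetneq Q$ with $\sum|P|\le|Q|/2$ and*
$$\Big|1_QT(f1_{3Q})-\sum_P1_PT(f1_{3P})\Big|\lesssim\langle|f|\rangle_{3Q}1_Q\quad\text{a.e.}$$

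*Proof.* Let $P$ be any cube, of side $\ell$. Let $x,x'\in P$ and $y\notin3P$. Choose $j\ge0$ with $2^j\ell\le\rho(x-y)<2^{j+1}\ell$. Put $\omega_0=1$ and $\omega_j=\omega(2^{-j})$ for $j\geq 1$. Then
$$\|K(x,y)-K(x',y)\|+\|K(y,x)-K(y,x')\|\lesssim(2^j\ell)^{-\nu}\Big(\omega_j+\sum_{i\le m}1_{\{|y_i-x_i|<\ell^{a_i}\}}\Big).\tag{9}$$
Indeed, if all the indicators vanish, then $y$ has the same order relations with $x$ as with $x'$. For $j\ge1$, each difference is then zero or is controlled by (1). In the remaining cases we use the size bound.

The box $\{y\in B(x,2^{j+1}\ell):|y_i-x_i|<\ell^{a_i}\}$ contains $P$ and has measure $\lesssim2^{-j}(2^j\ell)^\nu$. Integrating (9) in $y$ thus gives Hörmander's condition. By the vector-valued Calderón–Zygmund theorem, an $L^{p_0}$-bounded operator whose kernel satisfies this condition is of weak type $(1,1)$; see [RRT, RT]. So $T$ is of weak type $(1,1)$.

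Let $M_{ij}$ be the uncentered maximal operator over the boxes just described, with $i,j$ fixed and $x,\ell$ arbitrary. It is conjugate to $M$ by a linear map, so it has the same weak $(1,1)$ norm. Put
$$\mathcal M=M+\sum_{i\le m}\sum_{j\ge0}2^{-j}M_{ij}.$$
The set $\{\mathcal Mh>C\lambda\}$ lies in the union of $\{Mh>\lambda\}$ and the sets $\{M_{ij}h>2^{j/2}\lambda\}$. Hence $\mathcal M$ is of weak type $(1,1)$. By (9), for a.e. $x,x'\in P$,
$$|T(h1_{(3P)^c})(x)-T(h1_{(3P)^c})(x')|\lesssim\inf_P\mathcal M|h|.\tag{10}$$

Now put $h=f1_{3Q}$ and $\lambda=C\langle|f|\rangle_{3Q}$. For $C$ large, the set
$$\Omega=\{x\in Q:\ |Th|>\lambda\text{ or }\mathcal M|h|>\lambda\}$$
has measure at most $2^{-\nu-2}|Q|$. Take the maximal dyadic $P\subset Q$ with $|P\cap\Omega|>2^{-\nu-1}|P|$. They cover $\Omega$ up to a null set. They satisfy $\sum|P|\le|Q|/2$ and $|P\cap\Omega|\le|P|/2$.

On $Q\setminus\bigcup P$ we have $|Th|\le\lambda$ a.e. For each $P$ we have $\inf_P\mathcal M|h|\le\lambda$, and hence $\langle|f|\rangle_{3P}\lesssim\lambda$. By the weak type of $T$, we have $|T(f1_{3P})|\lesssim\lambda$ on a subset of $P\setminus\Omega$ of positive measure. On that subset $|T(f1_{3Q\setminus3P})|\lesssim\lambda$. By (10), the same bound holds a.e. on $P$. ∎

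We now prove Theorem E. We may assume that its right side is finite. By density we may assume that $f$ is bounded with compact support. Let $Q_0$ be a dyadic cube with $\operatorname{supp}f\subset3Q_0$. It suffices to bound $\|1_{Q_0}Tf\|_{L^p(w)}$ uniformly in $Q_0$, since we can apply this to the $2^d$ dyadic cubes of side $2^j$ with a vertex at the origin and let $j\to\infty$.

For a dyadic cube $Q$ with center $z_Q$ and side $\ell$, put $L=8\ell$. Call $Q$ *tame* if
$$D(z_Q,2L)\le2^{\nu p}C_1W_0,$$
and *wild* otherwise. Any box $R$ of scale $L$ that meets $Q$ lies in $B(z_Q,2L)$, and this ball lies in $B(x,4L)$ for each $x\in R$. Thus, for such $R$:

* if $Q$ is tame, then $\Pi(R)\lesssim W_0$;
* if $Q$ is wild, then $R$ satisfies (7).

**The recursion.** Select $Q_0$. If a selected cube is tame, select the cubes $P$ given by Lemma 6. If a selected cube $Q$ is wild, select all its dyadic children $P$. In the wild case, for a.e. $x$,
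$$\Big|1_QT(f1_{3Q})-\sum_P1_PT(f1_{3P})\Big|(x)\le\mathcal E_Q(x):=1_Q(x)\int_{\{y\in3Q:\ \rho(x-y)\ge\ell/2\}}\|K(x,y)\|\,|f(y)|\,dy.$$

The selected tame cubes $Q$ have pairwise disjoint subsets $Q\setminus\bigcup P$ of measure at least $|Q|/2$. The sum of their measures is therefore finite, and a.e. point lies in only finitely many of them.

If $x$ lies in a wild cube of side $\ell$, then $D(x,32\ell)>C_1W_0\ge2$. But $D(x,r)\to1$ as $r\to0$ for a.e. $x$. So a.e. point also lies in only finitely many selected wild cubes.

The recursion thus terminates at a.e. point, and
$$1_{Q_0}|Tf|\lesssim\sum_{Q\text{ selected, tame}}\langle|f|\rangle_{3Q}1_Q+\sum_{Q\text{ selected, wild}}\mathcal E_Q.\tag{11}$$
For $x\in Q$ and $y\in3Q$ we have $|x_i-y_i|<2\ell^{a_i}\le L^{a_i}/4$. So Lemma 2 applies to every pair $(x,y)$ occurring in (11). Note also that each $x$ lies in only one dyadic cube of a given side.

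**Tame terms.** For each shift of type $\mathbf 0$, let $\mathcal T$ be the family of $R\in\mathcal R$ that meet a selected tame cube of side $L_R/8$. By Lemma 2(a), the first sum in (11) is at most a constant times the sum of $S_{\mathcal T}|f|$ over these shifts.

Each tame cube $Q$ is associated with at most $2^d$ boxes $R$. If such an $R$ lies in $R_0\in\mathcal R$, then $Q\subset3R_0$. Using the disjoint subsets of the tame cubes, we see that $\mathcal T$ is $C$-Carleson. Lemma 4 gives
$$\|S_{\mathcal T}\|_{L^p(w)}\lesssim W_0^{1/p}\mathcal I(w).$$

**Wild terms.** Let $(x,y)$ contribute to $\mathcal E_Q$. Then $y\prec x$ and $\rho(x-y)\ge L/16$. For the type $\mathbf k$ of Lemma 2(b), we get $\tau(x-y)\le2^{4\bar a-k}$. Hence $\|K(x,y)\|\lesssim\eta_kL^{-\nu}$.

For each separated shift, let $\mathcal W$ be the family of its boxes that satisfy (7). The second sum in (11) is at most a constant times
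$$\sum_{\mathbf k}\eta_k\sum_{\text{separated shifts of type }\mathbf k}S_{\mathcal W}|f|.$$
Fix such a shift with $\eta_k>0$. By (2), $0<\Pi\le W_k$. Split $\mathcal W$ into the families on which
$$2^{-b}W_k<\Pi(R)\le2^{1-b}W_k,\qquad b\ge1.$$
Lemmas 5 and 4 give
$$\begin{aligned}\|S_{\mathcal W}\|_{L^p(w)}&\lesssim\sum_{b\ge1}\Big(b+k+\log^+\frac{W_k}{W_0}\Big)^2(1+k)\,(2^{-b}W_k)^{1/p}\,\mathcal I(w)\\&\lesssim(1+k)\Big(1+k+\log^+\frac{W_k}{W_0}\Big)^2W_k^{1/p}\,\mathcal I(w).\end{aligned}$$
There are at most $m(1+k)^{m-1}$ types with a given $k$. Summing over them proves Theorem E. ∎

## 6. Proofs of Theorems A–D

We use two model kernels. Let $0\le\psi\le1$ be Lipschitz, with $\psi=1$ on $[0,\frac14]$ and $\psi=0$ on $[\frac12,\infty)$. Put
$$K_0(x,y)=\rho(x)^{-\nu}\psi\Big(\frac{\rho(y)}{\rho(x)}\Big),\qquad K_1=1_{\{y\prec x\}}K_0,\qquad K_2=\tau(x-y)K_0.$$
On the support of $K_0$ we have $\rho(x-y)\approx\rho(x)$. Also $\rho$ is 1-Lipschitz for the metric, and $|\tau(x)-\tau(x')|\lesssim\rho(x-x')/\rho(x)$. So $K_0$ and $K_2$ satisfy the size bound and (1) with $\omega(t)=Ct$. The integral operators $T_1,T_2$ with kernels $K_1,K_2$ are dominated by $CM$. Thus $T_2$ is a causal CZO and $T_1$ is a causal CZO with jumps.

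### Proof of Theorem A

Let $k\ge5\bar a$, $y\prec x$ and $\tau(x-y)\le2^{4\bar a-k}$. Choose $i$ attaining the minimum in $\tau(x-y)$, and obtain $x'$ from $x$ by replacing $x_i$ with $y_i$. Then $K(x',y)=0$ and $\rho(x-x')\le2^{4-k/\bar a}\rho(x-y)$. By (1),
$$\eta_k\le\omega(2^{4-k/\bar a})\qquad(k\ge5\bar a).\tag{12}$$
The hypothesis on $\omega$ now gives $\sum_k(1+k)^{m+2}\eta_k<\infty$. Apply Theorem E with $W_k=[w]_{A_p^\uparrow}$ for all $k$, and then Lemma 1(c).

For sharpness, let $0<\varepsilon<1$ and
$$w=\rho^{(\nu-\varepsilon)(p-1)},\qquad f=\rho^{\varepsilon-\nu}1_{B(0,1)}.$$
The usual computation for power weights gives $[w]_{A_p^\uparrow}\lesssim\sup_{x,r}D(x,r)\lesssim\varepsilon^{1-p}$. If $\tau(x)\ge\frac12$ and $\rho(x)<1$, then for a small $c>0$,
$$T_2f(x)\gtrsim\rho(x)^{-\nu}\int_{B(0,c\rho(x))}f\gtrsim\varepsilon^{-1}f(x).$$
The set $\{\tau\ge\frac12\}$ is invariant under the dilations $x\mapsto(\lambda^{a_i}x_i)_i$, so it carries a fixed fraction of $\int f^pw$. Hence $\|T_2\|_{L^p(w)}\gtrsim1/\varepsilon$, and the exponent must be at least $1/(p-1)$. The kernel $K_2(-y,-x)$ is also causal. By duality and the same example for $p'$, its operator requires exponent at least 1. ∎

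### Proof of Theorem B

For part 1, Lemma 1 shows that $W_k=2^{-kp(1-\theta)}[w]_{A_p^\uparrow}^\theta$ is a majorant for $w^\theta$. Since $\eta_k\lesssim1$, Theorem E gives
$$\|T\|_{L^p(w^\theta)}\lesssim(1-\theta)^{-m-3}[w]_{A_p^\uparrow}^{\theta\beta}.$$

For part 2, write $x=(x_1,\tilde x)$, $\rho(\tilde x)=\rho(0,\tilde x)$ and $\tilde\nu=\nu-a_1$. Define
$$w(x)=e^{-x_1}v(\tilde x),\qquad v(\tilde x)=(1+\rho(\tilde x))^{\nu p-\tilde\nu}.$$
Since $\nu p-\tilde\nu>\tilde\nu(p-1)$, the function $v^{1-p'}$ is integrable on $\mathbb R^{d-1}$. Let $\tilde B$ be the ball of radius $r$ about $\tilde z$. Integrating in $x_1$ gives
$$w(B_0^+(z,r))\,\sigma(B_0^-(z,r))^{p-1}\lesssim\min(1,r^{a_1})^p\int_{\tilde B}v\ \Big(\int_{\tilde B}v^{1-p'}\Big)^{p-1}.$$
If $r\le1$ or $\rho(\tilde z)\ge2r$, then $v$ is comparable to a constant on $\tilde B$, and the right side is $\lesssim r^{a_1p+\tilde\nu p}=r^{\nu p}$. Otherwise $\int_{\tilde B}v\lesssim r^{\nu p}$ and the other factors are bounded. So $w\in A_p^\uparrow$.

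Let $f=1_{(-1,0)^d}$, which lies in $L^p(w)$, and let
$$\Gamma=\{x\in(0,\infty)^d:\ x_1<1,\ \rho(\tilde x)>10\}.$$
On $\Gamma$ we have $T_1f(x)=\rho(\tilde x)^{-\nu}$ and $M_0^-f(x)\ge(2\rho(\tilde x))^{-\nu}$. But
$$\int_\Gamma\rho(\tilde x)^{-\nu p}\,w\,dx\approx\int_\Gamma\rho(\tilde x)^{-\tilde\nu}\,dx=\infty.$$
So both operators are unbounded.

For the half-plane, the causal Beurling transform has kernel a constant multiple of
$$1_{\{x_1>y_1\}}\big((x_1-y_1)+i(x_2-y_2)\big)^{-2}.$$
For $x\in\Gamma$ and $y\in(-1,0)^2$, the real part of this expression is at most $-cx_2^{-2}$. The same divergence follows. ∎

### Proof of Theorem C

*Part 1, sufficiency.* If $\omega(t)=Ct^\alpha$, then (12) gives $\eta_k\lesssim2^{-\alpha k/\bar a}$. By Lemma 1(a), $W_k=C_\varepsilon2^{\varepsilon k}$ is a majorant for each $\varepsilon>0$. The series in Theorem E converges once $\varepsilon<p\alpha/\bar a$.

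*Part 1, necessity.* Fix $0<\alpha\le1$. For $z\in\mathbb R^d$ and $r>0$ put
$$\phi_\pm(x)=\min\Big\{1,\ \frac1r\operatorname{dist}_\rho\big(x,\ \mathbb R^d\setminus B_0^\pm(z,2r)\big)\Big\}^\alpha.$$
The kernels $r^{-\nu}\phi_+(x)\phi_-(y)$ define positive causal CZOs $T_{z,r}$ with $\omega(t)=Ct^\alpha$. All their constants, including their $L^2$ norms, are uniform in $z$ and $r$.

Their norms on $L^p(w)$ are also uniformly bounded. Otherwise we could choose $T_{z_j,r_j}$ of norm at least $4^j$, and by positivity $\sum_j2^{-j}T_{z_j,r_j}$ would be an unbounded causal CZO with a Hölder kernel.

We have $\phi_\pm\ge\gamma^\alpha$ on $B_\gamma^\pm=B_\gamma^\pm(z,r)$. Testing $T_{z,r}$ on $\sigma1_{B_\gamma^-}$ gives
$$\gamma^{2\alpha}r^{-\nu}w(B_\gamma^+)^{1/p}\sigma(B_\gamma^-)^{1/p'}\le C_{\alpha,w}.$$
Thus $[w]_{p,\gamma}\le C_{\alpha,w}^p\gamma^{-2\alpha p}$, and $\alpha$ is arbitrary.

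*Part 2.* Here $\eta_k=0$ unless $2^{-k}\ge2^{-4\bar a}\delta$. For these finitely many $k$, Lemma 1(a) allows $W_k=[w]_{p,c\delta}$ with $c=c_02^{-4\bar a-2}$. Put $W_k=\infty$ for the other $k$, and apply Theorem E and Lemma 1(c). ∎

### Proof of Theorem D

As in [ST], put $\Sigma=\int_s^t(A^{ij}(r))\,dr$. Then $u(t,x)=\iint\Phi(t,s,x-y)f(s,y)\,dy\,ds$, where
$$\Phi(t,s,x)=1_{\{t>s\}}\,e^{-(t-s)}\,\frac{\exp(-\frac14\langle\Sigma^{-1}x,x\rangle)}{(4\pi)^{n/2}(\det\Sigma)^{1/2}}.$$
For $t>s$, the Fourier transform of $\Phi$ in $x$ is $e^{-(t-s)-\langle\Sigma\xi,\xi\rangle}$. Plancherel's theorem in $x$ and Young's inequality in $t$ show that $f\mapsto u$ and $f\mapsto\partial_{ij}u$ are bounded on $L^2$.

Let $K$ be $\Phi$ or $\partial_{ij}\Phi$. The matrix $\Sigma$ is Lipschitz in $(t,s)$ and comparable to $(t-s)I$. Differentiating, we get for a.e. $t>s$, with $\nu=n+2$,
$$|K|+(t-s)^{1/2}|\nabla_xK|+(t-s)\big(|\partial_tK|+|\partial_sK|\big)\le C(t-s)^{-\nu/2}e^{-c|x-y|^2/(t-s)}.$$
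In particular $K$ is continuous across $t=s$ when $x\neq y$. So both operators are causal CZOs with $\omega(t)=Ct$. The same bound gives $\eta_k\le Ce^{-c_12^k}$, where $c_1>0$ depends only on $n$ and the ellipticity constants.

Take $\varepsilon_0=c_0c_1/8$. By Lemma 1(a), $W_k=We^{c_12^k/2}$ is a majorant. The series in Theorem E converges, and Lemma 1(c) gives the bounds for $u$ and $D_x^2u$. The bound for $\partial_tu$ follows from the equation. This proves the theorem for bounded compactly supported $f$. The general case follows by density, since $\Phi\ge0$ and convergence in $L^p(w)$ implies convergence in $L^1_{\rm loc}$. ∎

**Remarks.**

1. Some restriction on $\varepsilon_0$ is necessary. The weight $w=e^{bx_1-t}$ satisfies $[w]_{p,\gamma}\lesssim e^{b^2/(2\gamma)}$. For $A^{ij}=\delta_{ij}$, the map $f\mapsto u$ is convolution with a positive kernel, and its norm on $L^p(w)$ is $\int_0^\infty e^{t(b^2/p^2-1-1/p)}dt$. This is infinite when $b^2\ge p^2+p$.
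2. For $d=1$, Theorem C(2) with $\delta=1$ shows that the Dini condition alone suffices. I do not know whether the factor $\log^{m+2}(e/t)$ in Theorem A can be removed when $d\ge2$.
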